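# A separator theorem for modules over tame algebras, and Elek's amenability conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every module over a tame algebra has a submodule of bounded codimension that splits into two summands, each of at most two thirds the original dimension. We deduce Elek's conjecture that tame and amenable representation type coincide, over every perfect field. We also prove his conjecture that, for amenable algebras over finite fields, the ranks of finitely many matrices determine a module up to a small error.

## 1. Introduction

Throughout, $A$ is an algebra of finite dimension $a$ over a field $k$, $K$ is an algebraic closure of $k$, and $A_K=A\otimes_kK$. Modules are finite-dimensional unless they are displayed as bimodules. "Tame" includes finite representation type.

The algebra $A$ is **amenable** (of amenable representation type) if for every $\varepsilon>0$ there is an $L_\varepsilon$ with the following property. Every module $M$ has a submodule of dimension at least $(1-\varepsilon)\dim M$ that is a direct sum of modules of dimension at most $L_\varepsilon$.

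Elek [El] introduced this notion over finite fields, and Eckert studied it over arbitrary fields. Elek's conjecture, as stated in [E1, E2, E3], is that *an algebra is amenable if and only if it is tame*.

### Previous results

The best results I know of are the following.

- Elek [El] proved that string algebras are amenable and that wild Kronecker algebras are not.
- Eckert proved amenability for tame hereditary and tame concealed algebras [E1, E2], and for special biserial and clannish algebras [E4].
- For tubular canonical algebras he obtained partial results, concerning modules of integral slope [E5].
- He also showed that finitely controlled wild algebras are not amenable [E3].

The positive results all use a known description of the indecomposable modules. No such description is available for a general tame algebra.

### New results

**Theorem A.** *Let $k$ be algebraically closed, let $A$ be tame, and put $C=2000a^4$. Every module $M$ has a submodule $M'\oplus M''$ of codimension at most $C$ with*
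$$\dim M',\ \dim M''\le \tfrac23\dim M .$$
*Consequently $A$ is amenable, with $L_\varepsilon=3C/\varepsilon$.*

The order $1/\varepsilon$ is optimal already for the Kronecker algebra (see the end of §4).

**Theorem B.** *Over any field, if $A_K$ is tame then $A$ is amenable. If $k$ is perfect, for example finite or algebraically closed, then $A$ is amenable if and only if $A_K$ is tame.*

Perfectness is needed for the equivalence. Over $k=\mathbb F_3(u,v)$, the field $A=k(u^{1/3},v^{1/3})$ is amenable, while $A_K\cong K[x,y]/(x^3,y^3)$ is wild.

For a matrix $R$ over $A$ and a module $M\neq0$, let $\operatorname{rk}_M(R)$ be the rank of $R$ acting on a power of $M$, divided by $\dim M$. The next statement is Conjecture 1 in the arXiv version of [El]. The main theorem of that paper is the case of string algebras.

**Theorem C.** *Let $k$ be finite and $A$ amenable. For every $\varepsilon>0$ there are $\delta>0$ and a finite set $\mathcal R$ of matrices over $A$ with the following property. If nonzero modules $M,N$ satisfy*
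$$\left|\frac{\dim M}{\dim N}-1\right|\le\delta\quad\text{and}\quad |\operatorname{rk}_M(R)-\operatorname{rk}_N(R)|\le\delta\ \text{ for all }R\in\mathcal R,$$
*then they have isomorphic submodules of dimension at least $(1-\varepsilon)\max(\dim M,\dim N)$.*

This is a module analogue of the Newman–Sohler theorem for graphs [NS].

### Method and credit

Parts of our argument resemble the approach of Jun and Sistko [JS] to representations over $\mathbb F_1$. They replace a representation by its coefficient quiver, in the sense of Ringel [Ri], so that summands become connected components. They then detect representation type by gluing copies of coefficient quivers and counting the results.

We work with a presentation matrix, revealed one layer at a time. Each layer that merges components is, up to scalars, an $\mathbb F_1$-representation of a single arrow or loop. Its coefficient quiver is a union of paths, so component sizes are easy to control. The main new step is Lemma 3: a component has at most four independent outgoing attachments. With five, gluing copies would produce too many modules for a tame algebra.

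The layer-by-layer procedure is a form of the reduction algorithms of Drozd and Belitskii [Dr, CB, Se]. Eckert [E3, E4] earlier applied graph separators to explicitly known coefficient quivers.

## 2. Counting parameters

In §§2–4 the field $k$ is algebraically closed. Drozd's theorem [Dr, CB] says that $A$ is either tame or wild. We use the following properties of the two cases.

- If $A$ is **tame**, then for each $n$ there are finitely many $A$-$k[T]$-bimodules $B$, free of finite rank over $k[T]$, such that every indecomposable of dimension at most $n$ is some $B/(T-\lambda)B$.
- If $A$ is **wild**, there is an $A$-$k\langle x,y\rangle$-bimodule $B$, free of finite rank on the right, such that $B\otimes-$ takes non-isomorphic modules to non-isomorphic modules.

A *family* of modules over a variety $\mathcal X$ is given by action matrices whose entries are regular functions on $\mathcal X$. We also allow the cokernels of a regular family of maps between fixed projective modules. These become families of the first kind after a finite stratification of $\mathcal X$.

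The following count is standard; compare [Pe].

**Lemma 1.** *Suppose each isomorphism class in a family over $\mathcal X$ is a subset of dimension at most $s$. Suppose also that every member occurs, up to isomorphism, in one of finitely many families over varieties of dimension at most $t$. Then $\dim\mathcal X\le s+t$. If $A$ is tame and all members have dimension at most $n$, one may take $t=n$.*

*Proof.* Let $\mathcal Y$ be the disjoint union of the other parameter varieties. The pairs in $\mathcal X\times\mathcal Y$ giving isomorphic modules form a constructible set. It maps onto $\mathcal X$, and its fibres over $\mathcal Y$ have dimension at most $s$. For the last claim, take direct sums of at most $n$ one-parameter families. ∎

Let $P=P_1\oplus P_0$ with $P_1,P_0$ projective. Inside $\operatorname{End}_A(P)$ put
$$\Gamma(P)=\operatorname{End}_A(P_1)\times\operatorname{End}_A(P_0),\qquad H(P)=\operatorname{Hom}_A(P_1,P_0).$$
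Two elements of $H(P)$ have isomorphic cokernels if and only if they are conjugate under $\Gamma(P)^\times$. This follows from uniqueness of minimal presentations and the Krull–Schmidt theorem. The *rank* of a map always means its $k$-linear rank.

## 3. Revealing a presentation

A **stage** on $P$ is a triple $(\Lambda,E,m)$, where $m\in H(P)$, $\Lambda\subseteq\Gamma(P)$ is a unital subalgebra, and $E\subseteq H(P)$ is a $\Lambda$-subbimodule. We require three conditions.

**(S1)** $[g,m]=gm-mg\in E$ for all $g\in\Lambda$.

**(S2)** For every $r$, if $x,y\in m^{\oplus r}+\operatorname{Mat}_r(E)$ and $g\in\Gamma(P^r)$ satisfy $gx=yg$, then $g\in\operatorname{Mat}_r(\Lambda)$.

**(S3)** There is a bimodule composition series $E=E_0\supset E_1\supset\dots\supset0$ in which every pure tensor of every factor is represented by a map of rank at most $a$.

In (S3) we use that a simple bimodule has the form $V\otimes_kW$, with $V$ a simple left module and $W$ a simple right module. Think of $E$ as the part of the matrix that has not yet been revealed.

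**The initial stage.** If $P_1$ and $P_0$ are free, then $(\Gamma(P),H(P),m)$ is a stage for every $m$. Conditions (S1) and (S2) are trivial. For (S3), take matrices over the terms of a bimodule composition series of $\operatorname{End}_A(A)$. In each factor, some nonzero pure tensor is represented by a matrix $z$ with a single nonzero entry. Every other pure tensor is represented by some $gzg'$.

A **piece** of a stage is a primitive idempotent $e\in\Lambda$. Its **size** is $\dim eP$. The list of sizes in a decomposition of $1$ into orthogonal pieces does not depend on the decomposition. By (S1), for any idempotent $e\in\Lambda$,
$$m\equiv eme+(1-e)m(1-e)\pmod E. \tag{1}$$
Thus the pieces play the role of the components of the revealed coefficient quiver.

**Lemma 2.** *The following operations take stages to stages.*

1. *Translation: replace $m$ by $m+z$ with $z\in E$.*
2. *Restriction: pass to $(e\Lambda e,eEe,eme)$ on $eP$, for an idempotent $e\in\Lambda$.*
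3. *Refinement: if $E\ne0$, pass to $(\Lambda',E_1,m)$, where $\Lambda'=\{g\in\Lambda:[g,m]\in E_1\}$.*

*Proof.* Translation is clear.

For restriction, (S1) is clear. For (S2), add $((1-e)m(1-e))^{\oplus r}$ to both $x$ and $y$, extend $g$ by zero, and use (1). For (S3), use the series $eE_je$. Its factors $eV\otimes We$ are simple or zero.

For refinement, (S1) holds by definition. For (S2), suppose $g(m^{\oplus r}+z)=(m^{\oplus r}+z')g$ with $z,z'\in\operatorname{Mat}_r(E_1)$. Then $g\in\operatorname{Mat}_r(\Lambda)$, so $[g,m^{\oplus r}]=z'g-gz$ has entries in $E_1$. Hence $g\in\operatorname{Mat}_r(\Lambda')$.

For (S3), take a factor $V\otimes W$ of $E_1$ and ascending $\Lambda'$-composition series $(V_i)$ of $V$ and $(W_j)$ of $W$. Refine the factor by the subspaces $V_{i-1}\otimes W+V_i\otimes W_j$. Pure tensors in the new factors lift to pure tensors in $V\otimes W$. ∎

The next lemma is the only place in the proof of Theorem A where tameness is used.

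**Lemma 3 (four attachments).** *Let $A$ be tame, and let $e$ be a piece of a stage $(\Lambda,E,m)$. Put $J=\operatorname{rad}\Lambda$ and $c=eme$. There are $f\in e+Je$ and $f'\in e+eJ$ with*
$$\operatorname{rank}(mf-fc)\le4a,\qquad \operatorname{rank}(f'm-cf')\le4a .$$

*Proof.* Define $\partial:\Lambda e\to Ee$ by $\partial f=mf-fc=[m,f]e$.

Since $e$ is primitive, $\dim We\le1$ for every simple right module $W$. So $E_je/E_{j+1}e$ is zero or a simple left $\Lambda$-module, and all its elements are pure tensors. They therefore have representatives in $E_je$ of rank at most $a$. Note also that $E_jJ\subseteq E_{j+1}$.

*Step 1: choosing attachments.* Suppose $z_1,\dots,z_{i-1}$ have been chosen, and put
$$B_i=\partial(Je)+\sum_{l<i}\Lambda z_l .$$
If $B_i\ne Ee$, let $j_i$ be the largest index with $B_i+E_{j_i}e=Ee$. Choose $z_i\in E_{j_i}e$ of rank at most $a$ outside
$$D_i=B_i+E_{j_i+1}e .$$
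By simplicity, $\Lambda z_i+E_{j_i+1}e=E_{j_i}e$. Hence the indices $j_i$ strictly increase.

Suppose $B_i=Ee$ for some $i\le5$. Write $\partial e=\partial f_0+\sum_{l<i}g_lz_l$ with $f_0\in Je$ and $g_l\in\Lambda$. Then $f=e-f_0$ is as required. So assume that $z_1,\dots,z_5$ all exist. We shall contradict tameness.

*Step 2: adjusting $m$.* Lift matrix units of the simple factor of $\Lambda/J$ containing the image of $e$ to matrix units $e_{st}\in\Lambda$ with $e_{11}=e$. Then $\Lambda e=Je\oplus\bigoplus_ske_{s1}$.

Fix $i$ and write $\partial e_{s1}=b_s+y_s$ with $b_s\in B_i$ and $y_s\in E_{j_i}e$. Put
$$m_i=m-\sum_sy_se_{1s}\in m+E_{j_i}.$$
Then $m_ie_{s1}-e_{s1}c=b_s$. For $f\in Je$ we have $m_if-fc\in\partial f+E_{j_i+1}e$. Thus $D_i$ contains all of the following:
$$m_if-fc\ \ (f\in\Lambda e),\qquad \Lambda z_l\ \ (l\ne i),\qquad z_i\,eJe. \tag{2}$$
Choose a linear form $\varphi_i$ on $Ee$ with $\varphi_i(D_i)=0$ and $\varphi_i(z_i)=1$.

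*Step 3: gluing copies.* Let $\mathcal X$ be the affine space of tuples $Y=(Y_1,\dots,Y_5)$ of $r\times2r$ matrices of the form $(I_r\mid *)$. It has dimension $5r^2$, and $Y$ is determined by the five subspaces $\ker Y_i\subset k^{2r}$.

Consider
$$\widehat P=(eP)^{2r}\oplus\bigoplus_{i=1}^5P^r,$$
with summands numbered $0,1,\dots,5$. Define $m(Y)\in H(\widehat P)$ as follows. Its diagonal blocks are $c^{\oplus2r},m_1^{\oplus r},\dots,m_5^{\oplus r}$. Its $(i,0)$ block is $Y_i\otimes z_i$ for $1\le i\le5$. All other blocks are zero.

Let $G=\Gamma(\widehat P)^\times$. Choose a linear form $\chi$ on $e\Gamma(P)e$ with $\chi(e)=1$ and $\chi(eJe)=0$. For $g\in G$, let $h(g)\in\operatorname{Mat}_{2r}(k)$ be obtained by applying $\chi$ to the entries of the block $g_{00}$.

Suppose $g\,m(Y)=m(Y')g$. Add $((1-e)m(1-e))^{\oplus2r}$ to both maps and extend $g$ by zero. By (1) and (S2), all entries of $g$ lie in $\Lambda$. The $(i,0)$ block of the equation reads
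$$g_{i0}\,c^{\oplus 2r}+\sum_{l=1}^5g_{il}(Y_l\otimes z_l)=(Y_i'\otimes z_i)g_{00}+m_i^{\oplus r}g_{i0}.$$
Apply $\varphi_i$ to each entry. By (2), and since $e\Lambda e=ke\oplus eJe$, we get
$$R_iY_i=Y_i'\,h(g)$$
for some scalar matrix $R_i$. If $h(g)$ is invertible, it follows that
$$h(g)\ker Y_i=\ker Y_i'\qquad(1\le i\le5). \tag{3}$$

*Step 4: counting.* The set $G^\circ=\{g:\det h(g)\ne0\}$ is an open neighbourhood of $1$ in $G$. Orbit maps are open onto their orbits, so $G^\circ\cdot m(Y)$ is open in $G\cdot m(Y)$.

Let $\mathcal O\subseteq\mathcal X$ be an isomorphism class of the family $\operatorname{coker}m(Y)$. By (3), each point of $\mathcal O$ has an open neighbourhood in $\mathcal O$ that lies in a single $\mathrm{GL}_{2r}$-orbit of quintuples of subspaces. Hence $\dim\mathcal O\le4r^2$.

The cokernels have dimension at most $7r\dim P$. Lemma 1 now gives
$$5r^2\le4r^2+7r\dim P,$$
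which is false for large $r$. This proves that $f$ exists.

The proof for $f'$ is the same with rows and columns interchanged. One uses $eE$, the right submodules $z_i\Lambda$, and $2r\times r$ matrices $Y_i$ in the blocks $(0,i)$. The resulting equation is $h(g)Y_i=Y_i'R_i$, and images replace kernels in (3). ∎

**Lemma 4 (detaching a piece).** *In the situation of Lemma 3 there is a piece $e'$, conjugate to $e$, with*
$$\operatorname{rank}\big(m-e'me'-(1-e')m(1-e')\big)\le8a.$$

*Proof.* The element $w=f'f\in e+eJe$ is invertible in $e\Lambda e$. Put $e'=fw^{-1}f'$. This is an idempotent congruent to $e$ modulo $J$, so it is conjugate to $e$. Since $(1-e')f=0$ and $f'(1-e')=0$, we have
$$(1-e')me'=(1-e')(mf-fc)w^{-1}f',$$
$$e'm(1-e')=fw^{-1}(f'm-cf')(1-e').$$
Each of these has rank at most $4a$. ∎

## 4. Proof of Theorem A

Fix a real number $L\ge a$. Call a piece **large** if its size is at least $L$.

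**Lemma 5.** *Let $(\Lambda,E,m)$ be a stage with $E\ne0$ and no large piece. There is $z\in E$ such that all pieces of the refinement of $(\Lambda,E,m+z)$ have size less than $2L$. Moreover $\operatorname{rank}z\le ab$, where $b$ is the number of large pieces in a decomposition of $1$ in that refinement.*

*Proof.* Write $F=E/E_1=\operatorname{Hom}_k(U,V)$ with $U,V$ simple left $\Lambda$-modules. The pure tensors of $F$ are the maps of rank at most one. The derivation
$$\theta:\Lambda\to F,\qquad \theta(g)=[g,m]+E_1,$$
has kernel $\Lambda'$. The radical $J$ of $\Lambda$ annihilates $F$ on both sides, so $\theta(J)$ is a subbimodule. It is therefore $F$ or $0$.

If $\theta(J)=F$, then $\Lambda=\Lambda'+J$. The pieces of $\Lambda'$ are then pieces of $\Lambda$, and we take $z=0$.

Now suppose $\theta(J)=0$. Derivations of the separable algebra $\Lambda/J$ are inner, so $\theta(g)=gx-xg$ for some $x\in F$. Thus $J\subseteq\Lambda'$, and $\Lambda'/J$ is the centralizer of $x$. Translating $m$ by $z$ replaces $x$ by $x+\bar z$, where $\bar z$ is the class of $z$ in $F$.

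View $x$ as a representation of a single arrow if $U\not\cong V$, and of a single loop if $U=V$. An indecomposable summand of $x$ of total dimension $\ell$ gives a piece of $\Lambda'$ that is a sum of $\ell$ pieces of $\Lambda$. Pieces belonging to the other simple factors of $\Lambda/J$ are unchanged.

If $U\not\cong V$, then $\ell\le2$, and we take $z=0$.

If $U=V$, let $s<L$ be the size of the pieces belonging to $V$. Put $\ell=\lceil L/s\rceil$, so that $L\le\ell s<2L$. Apart from its eigenvalue, a Jordan block of $x$ of length $n$ has a path as its coefficient quiver. Delete at most $\lfloor n/\ell\rfloor$ arrows to cut this path into $\lfloor n/\ell\rfloor$ paths on $\ell$ vertices and possibly one shorter path.

Each deletion changes $x$ by a pure tensor. By (S3) it is realized by an element of $E$ of rank at most $a$. Let $z$ be the sum of these elements over all Jordan blocks. Each path on $\ell$ vertices gives a large piece, so $\operatorname{rank}z\le ab$. ∎

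**Proposition 6.** *Let $A$ be tame, $P_1,P_0$ free, and $m\in H(P)$. There is $\widetilde m\in H(P)$ with*
$$\operatorname{rank}(m-\widetilde m)\le 9a\dim P/L$$
*that is block diagonal for a decomposition of $1\in\Gamma(P)$ into orthogonal idempotents of rank less than $2L$.*

*Proof.* Start with the initial stage, whose pieces have size at most $a$. Repeat the following steps.

1. If there is a large piece, take $e'$ from Lemma 4. Replace $m$ by $e'me'+(1-e')m(1-e')$, which is a translation by (1). Set aside the block $e'me'$ and restrict to $1-e'$. The sizes of the remaining pieces do not change.
2. If there is no large piece and $E\ne0$, translate and refine as in Lemma 5.

All pieces always have size less than $2L$. Each step decreases $\dim P+\dim E$ for the current stage, so the process ends with $E=0$. By (S1), the remaining map is then block diagonal with respect to its pieces. Let $\widetilde m$ be its direct sum with the blocks set aside.

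At most $\dim P/L$ large pieces are set aside, where $P$ is the original module. Each costs rank at most $8a$ in step 1. Step 2 costs at most $a$ for each large piece it creates, and all of these are set aside before step 2 is used again. The bound follows. ∎

**The separator.** Let $n=\dim M$. If $n\le C$, take $M'=M''=0$. Otherwise choose a presentation $m:A^{an}\to A^n$ of $M$, so that $\dim P\le2a^2n$. Proposition 6 with $L=n/8$ gives $\widetilde m$ with
$$\operatorname{rank}(m-\widetilde m)\le\rho:=144a^3 .$$

The module $\widetilde M=\operatorname{coker}\widetilde m$ has dimension within $\rho$ of $n$. It is a direct sum of modules of dimension less than $n/4$. Group these as $\widetilde M=\widetilde M_1\oplus\widetilde M_2$, with dimensions differing by at most $n/4$. Since $n\ge12\rho$,
$$\dim\widetilde M_i\le\frac{n+\rho}2+\frac n8\le\frac{2n}3 .$$

Both $M$ and $\widetilde M$ map onto $Q=P_0/(\operatorname{im}m+\operatorname{im}\widetilde m)$, with kernels of dimension at most $\rho$. Let $U\subseteq M$ be a vector space complement to the first kernel. Then $\{v\in M:Av\subseteq U\}$ is a submodule of codimension at most $a\rho$, and it embeds in $Q$. Do the same for $\widetilde M$, and let $N\subseteq Q$ be the intersection of the two images.

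The module $N$ has codimension at most $2a\rho$ in $Q$. It embeds in both $M$ and $\widetilde M$, with codimension at most $3a\rho$. View it inside $\widetilde M$ and put $M'=N\cap\widetilde M_1$ and $M''=N\cap\widetilde M_2$. Then $M'\oplus M''\subseteq N$ embeds in $M$, and
$$\dim(M'\oplus M'')\ge\dim\widetilde M-6a\rho\ge n-7a\rho\ge n-C .$$

**Amenability.** We iterate as in [LT]. Given $L_\varepsilon$, keep applying the separator to every summand of dimension greater than $L_\varepsilon$.

For $j\ge0$, consider the summands that are split and whose dimensions lie in $\big((3/2)^jL_\varepsilon,\ (3/2)^{j+1}L_\varepsilon\big]$. None is a descendant of another, so their sum is direct. Hence there are at most $(2/3)^jn/L_\varepsilon$ of them.

Summing over $j$, the total loss of dimension is at most $3Cn/L_\varepsilon$. Taking $L_\varepsilon=3C/\varepsilon$ proves Theorem A. ∎

**Optimality.** Let $M$ be an indecomposable preprojective Kronecker module. A submodule of codimension $c$ is a direct sum of preprojectives. In $M$ and in each summand, the dimension at the sink exceeds that at the source by one. So there are at most $c+1$ summands. Letting $\dim M\to\infty$ gives $L_\varepsilon\ge(1-\varepsilon)/\varepsilon$.

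## 5. Packing copies of a module

From now on $k$ is arbitrary. For modules $X\ne0$ and $N$, and a subspace $U\subseteq X$, put
$$N_U=\sum_{f\in\operatorname{Hom}_A(X,N)}f(U),\qquad \sigma_X(N)=\min_{U\ne0}\frac{\dim N_U}{\dim U}.$$
Clearly $\sigma_X(N^d)=d\,\sigma_X(N)$.

The next lemma is a criterion of Hall–Rado type. Kerkmann and Reineke [KR] give a related criterion in which both modules are replaced by powers. Here the target stays fixed.

**Lemma 7.** *If $X^t$ embeds in $N$, then $t\le\sigma_X(N)$. Conversely, $X^t$ embeds in $N$ for some $t\ge\sigma_X(N)-\gamma$, where $\gamma$ depends only on $k$ and $\dim X$.*

*Proof.* An embedding of $X^t$ maps $U^t$ into $N_U$. This proves the first claim. For the second, put $x=\dim X$ and $s=\lfloor\sigma_X(N)\rfloor$.

*Finite $k$.* Let $\nu$ be the number of pairs $(U,u)$ with $U$ a subspace of $X$ and $u\in X$. Choose $b$ with $|k|^b>\nu$. Start with the subspace $Y=0$ of $N$. For $j=1,\dots,s$ do the following.

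(i) While some pair $(U,u)$ is such that the image of $N_{ku}$ in $N/(N_U+Y)$ has dimension strictly between $0$ and $b$, add fewer than $b$ vectors to $Y$ to kill that image.

(ii) Choose $f_j:X\to N$ such that $f_j(u)\notin N_U+Y$ for every pair whose image is still nonzero. Then add $f_j(X)$ to $Y$.

The choice in (ii) is possible because a uniformly random homomorphism fails for a given pair with probability at most $|k|^{-b}$. Each pair is treated in (i) at most once during the whole process. So (i) adds at most $b\nu$ dimensions in total.

For the final $Y$, put $U=\{u:N_{ku}\subseteq Y\}$. This is a subspace, and $N_U\subseteq Y$. For $u\notin U$, the image attached to $(U,u)$ was nonzero throughout. Hence each step (ii) increased $\dim(N_U+Y)$ by at least $x-\dim U$. Therefore
$$\dim Y\ge\dim N_U+s(x-\dim U)\ge sx .$$

It follows that $(f_1,\dots,f_s):X^s\to N$ has kernel of dimension at most $b\nu$. Deleting a copy of $X$ in which some kernel vector has a nonzero component lowers the dimension of the kernel. After at most $b\nu$ deletions the map is injective.

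*Infinite $k$.* We show that $\gamma=x+1$ works, so we may assume $s>x$. Let $(h_l)$ be a basis of $\operatorname{Hom}_A(X,N)$. Over the rational function field $k'=k(\xi_{il}:i\le s)$, put
$$F_i=\sum_l\xi_{il}h_l,\qquad Y_j=\sum_{i\le j}\operatorname{im}F_i,\qquad U_j=\{u\in X\otimes k':h_l(u)\in Y_j\text{ for all }l\}.$$
The $U_j$ increase, so $U_{t-1}=U_t$ for some $t$ with $s-x\le t\le s$.

The reduced echelon basis of $U_t$ is invariant under permutations of the first $t$ groups of variables. Since $U_t=U_{t-1}$, it involves only the first $t-1$ groups. It therefore involves no variables. So $U_t=U\otimes k'$ for some $U\subseteq X$, and $N_U\subseteq Y_t$.

Suppose $\sum_{i\le t}F_i(u_i)$ is a constant vector, that is, it lies in $N$. Applying $\partial/\partial\xi_{il}$ shows that $h_l(u_i)\in Y_t$. Thus every $u_i$ lies in $U_t$.

Consequently $F=(F_1,\dots,F_t)$ has its kernel inside $(U_t)^t$, and it maps $(U_t)^t$ onto $N_U\otimes k'$. Hence
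$$\operatorname{rank}F=\dim N_U+t(x-\dim U)\ge tx .$$
So $F$ is injective. As $k$ is infinite, some specialization of the variables in $k$ is injective too. ∎

**Lemma 8.** *Suppose a module of dimension $n>0$ contains $Z=\bigoplus_{i=1}^hZ_i^{\alpha_i}$, where $\dim Z_i\le L$. For every $\varepsilon>0$ it contains a power $X^t$ with $\dim X\le hL/\varepsilon$ and $\dim X^t\ge\dim Z-\varepsilon n$.*

*Proof.* Take $t=\lceil\varepsilon n/(hL)\rceil$ and $X=\bigoplus_iZ_i^{\lfloor\alpha_i/t\rfloor}$. The loss of dimension is at most $hL(t-1)\le\varepsilon n$. Also $\dim X\le n/t\le hL/\varepsilon$. ∎

## 6. Proof of Theorem B

### Tame implies amenable

Let $A_K$ be tame and fix $0<\varepsilon<1/5$. In this subsection, "bounded" means bounded in terms of $A$ and $\varepsilon$.

Choose bimodules $B_1,\dots,B_h$ that parametrize all indecomposable $A_K$-modules of dimension at most $3C/\varepsilon$. They are defined over a finite extension $k_1$ of $k$. We regard them as free $k_1[T]$-modules on which $A$ acts by matrices of polynomials of degree at most $D$, with $D\ge1$.

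Let $M$ be an $A$-module of dimension $n>0$, and apply Theorem A to $M\otimes K$. The resulting embedding and the parameters $\lambda$ of its summands are defined over a finite extension $k'\supseteq k_1$. Its degree $d=[k':k]$ need not be bounded.

As an $A$-module, $M\otimes k'\cong M^d$. Hence $M^d$ has a submodule
$$\bigoplus_jB_j\otimes_{k_1[T]}V_j$$
of dimension at least $(1-\varepsilon)dn$, where the $V_j$ are finite-dimensional $k_1[T]$-modules.

Decompose each $V_j$ using its invariant factors $\pi_1\mid\pi_2\mid\cdots$. This writes the submodule as a direct sum of modules $B_j/\pi B_j$. Put $w=\lceil D/\varepsilon\rceil$. There are two kinds of summand.

- **$\deg\pi\le w/\varepsilon$.** These summands have bounded dimension. Since the invariant factors form a divisibility chain, at most $w/\varepsilon$ distinct such $\pi$ occur for each $j$.
- **$g=\deg\pi>w/\varepsilon$.** Let $Z_j\subset B_j$ be the $A$-submodule generated by the vectors of degree less than $w$. It lies in degrees less than $w+D$. Its copies $T^{i(w+D)}Z_j$, for $0\le i<\lfloor g/(w+D)\rfloor$, embed independently in $B_j/\pi B_j$. They fill a fraction at least $\frac w{w+D}-\frac wg\ge1-2\varepsilon$ of it.

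Thus $M^d$ has a submodule of dimension at least $(1-3\varepsilon)dn$ that is a direct sum of copies of boundedly many modules of bounded dimension. By Lemma 8, $M^d$ contains a power $X^t$ of dimension at least $(1-4\varepsilon)dn$, where $\dim X\le L'$ for a bounded $L'$.

Lemma 7 gives $\sigma_X(M)=\sigma_X(M^d)/d\ge t/d$. Applying its converse, $M$ itself contains a power of $X$ of dimension at least
$$(1-4\varepsilon)n-\gamma L',$$
with $\gamma$ bounded. If $n\ge\gamma L'/\varepsilon$, this is at least $(1-5\varepsilon)n$. Otherwise $M$ already has bounded dimension. Hence $A$ is amenable.

### Wild implies not amenable

Let $k$ be perfect and $A_K$ wild. Take a bimodule $B$ as in §2, of rank $\ell$. It is defined over a finite Galois extension $k'/k$, say of degree $d$. A pair $(x,y)\in\operatorname{Mat}_r(k')^2$ gives an $A\otimes k'$-module $B(x,y)$. As an $A$-module it has dimension $n=d\ell r$.

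Suppose $A$ is amenable, and put $\varepsilon=1/(2ad^2\ell^2)$. For any $n$-dimensional $A$-module, choose bases of the small summands of a submodule as in the definition, and extend them to a basis of the module. Fix also a basis of $A$.

The coefficient quiver is then contained in a pattern determined by the dimensions of the small summands. There are at most $2^n$ such patterns. Each allows at most
$$S=a(L_\varepsilon n+\varepsilon n^2)=\tfrac12r^2+O(r)$$
nonzero coefficients.

*Finite $k$.* There are at most $2^n|k|^S$ isomorphism classes of $A$-modules of dimension $n$.

On the other hand, the pairs $(x,y)$ form at least $|k'|^{r^2}$ conjugacy classes. These stay distinct over $K$ by the Noether–Deuring theorem, so they give non-isomorphic $A\otimes k'$-modules.

By separability, such a module $Z$ is a direct summand of $k'\otimes_kZ$. The latter depends only on the underlying $A$-module, and it has at most $2^n$ isomorphism classes of direct summands. Therefore $|k|^{r^2}\le4^n|k|^S$, which is false for large $r$.

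*Infinite $k$.* The $A$-modules $B(x,y)$ form a polynomial family over the $k$-vector space $\operatorname{Mat}_r(k')^2$. After extending scalars to $K$, this becomes the family
$$\bigoplus_{\tau\in\operatorname{Gal}(k'/k)}B^\tau(x_\tau,y_\tau),\qquad (x_\tau,y_\tau)\in\operatorname{Mat}_r(K)^2,$$
over an affine space of dimension $2dr^2$.

Each conjugate $B^\tau$ also preserves non-isomorphism. By Krull–Schmidt, each isomorphism class in this family is a finite union of $(\mathrm{GL}_r)^d$-orbits. So it has dimension at most $dr^2$.

The parameters whose module fits one of the patterns in some basis form a constructible set. This set contains the $k$-points, which are Zariski dense, so it contains a dense open set. The module structures supported on a given pattern form a variety of dimension at most $S$. Lemma 1 gives $2dr^2\le dr^2+S$, which is false for large $r$. ∎

## 7. Proof of Theorem C

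We may assume $\varepsilon<1$. Put $\eta=\varepsilon/6$. Since $k$ is finite, there are only finitely many modules of each dimension. By amenability and Lemma 8, there is $L'\ge1$ such that every $M\ne0$ contains a power $X^t$ with
$$0<\dim X\le L',\qquad \dim X^t\ge(1-2\eta)\dim M .$$
Let $\gamma$ be a constant for Lemma 7 that is valid for all such $X$.

Fix $X$ and a subspace $U\subseteq X$ of dimension $l$. A presentation of $X$ identifies $\operatorname{Hom}_A(X,N)$ with the kernel of a matrix $R$ over $A$ acting on a power of $N$. Evaluating on a basis of $U$ identifies $N_U$ with the image of $\ker R^{\oplus l}$ under a row matrix $R'$ over $A$. Neither matrix depends on $N$, and
$$\frac{\dim N_U}{\dim N}=\operatorname{rk}_N\begin{pmatrix}R^{\oplus l}\\R'\end{pmatrix}-\operatorname{rk}_N\big(R^{\oplus l}\big).$$
Put these two matrices in $\mathcal R$ for each of the finitely many pairs $(X,U)$. Take $\delta\le\eta/L'$.

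Now let $M,N$ satisfy the hypotheses, and choose $X^t\subseteq M$ as above. Then
$$\frac{\sigma_X(N)}{\dim N}\ge\frac{\sigma_X(M)}{\dim M}-2\delta\ge\frac t{\dim M}-2\delta .$$
By Lemma 7, $N$ contains a power $X^{t'}$ of dimension at least $(1-4\eta)\dim N-\gamma L'$.

If $\dim N\ge\gamma L'/\eta$, the common submodule $X^{\min(t,t')}$ has dimension at least
$$(1-5\eta)\min(\dim M,\dim N)\ge(1-\varepsilon)\max(\dim M,\dim N).$$

Only finitely many pairs $M,N$ remain, up to isomorphism. Two modules with the same dimension and the same rank function are isomorphic [El, Proposition 4.1]. So we can enlarge $\mathcal R$ by finitely many matrices and decrease $\delta$ until the hypotheses force $M\cong N$ for these pairs. ∎
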